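\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[margin=1in]{geometry}

\newcommand{\mean}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\unif}{\textsf{Unif}}
\newcommand{\bern}{\textsf{Bern}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Optimal perfect sampling from a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a reversible Markov chain on an arbitrary state space, with
stationary distribution $\pi$ and spectral gap at least $\gamma$.  Assume that
steps of $P$ can be simulated, and that there is a set of probability at least
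$\alpha$ in which membership can be tested and on which $\pi$ can be sampled.
We give an algorithm that returns an exact draw from $\pi$ after at most
$60/(\gamma\alpha)$ such operations on average, and we prove that
$1/(4\gamma\alpha)$ are necessary.  The algorithm uses no coupling or
monotonicity.  It grows a branching version of the chain and returns one of
the branch points.  It also solves, for reversible geometrically ergodic
chains, the problem for which Bernoulli factories were introduced: exact
sampling from a drift and a minorization condition.  The earlier regenerative
algorithms for this problem have infinite expected running time.  When no large
set is available, an annealing schedule of $K$ levels yields an exact draw in
$O(K^2/\gamma)$ expected operations, which is again optimal up to a constant.
In particular, an exactly uniform point of a convex body given by a membership
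oracle can be drawn in expected polynomial time.
\end{abstract}

\section{Introduction}

Let $\pi$ be a probability distribution on a measurable space $\Omega$.  Write
$\pi(f) = \int f\,d\pi$, $\langle f,g\rangle = \pi(fg)$ and
$\|f\|^2 = \pi(f^2)$.  A draw from the Bernoulli distribution $\bern(p)$ is
called a flip of a $p$-coin.  A kernel $P$ is \emph{reversible} if
$\pi(dx)P(x,dy) = \pi(dy)P(y,dx)$.  For $\gamma \in (0,1]$, a Markov kernel
\emph{has gap $\gamma$} if
\begin{equation}
\label{EQN:gap}
\cE(f) := \langle f,(I-P)f\rangle \geq \gamma \var_\pi(f)
\quad\text{for all } f \in L^2(\pi).
\end{equation}
Metropolis--Hastings chains and random scan Gibbs samplers are reversible, and
every reversible geometrically ergodic chain has a positive
gap~\cite{robertsr1997,robertst2001}.

Running such a chain gives approximate draws from $\pi$.  The question here is
whether the ability to run it also gives exact draws, and at what price.

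\begin{definition}
\label{DEF:sampler}
A \emph{start of mass $\alpha > 0$} is a function $w:\Omega \to [0,1]$ with
$\pi(w) \geq \alpha$, together with the distribution
$\mu(dx) = w(x)\pi(dx)/\pi(w)$.  A \emph{sampler} is a randomized algorithm
that learns about $(\pi,P,w)$ only through three kinds of \emph{calls}:
\begin{enumerate}
\item a draw from $\mu$;
\item a \emph{step}, that is, a draw from $P(x,\cdot)$;
\item a flip of a $w(x)$-coin.
\end{enumerate}
Here $x$ can be any state returned by an earlier call, and the output must
also be such a state.  The sampler is \emph{perfect} for a class of triples
$(\pi,P,w)$ if on each of them it halts with probability 1 and its output has
distribution exactly $\pi$.  Its \emph{running time} $T$ is the number of calls.
\end{definition}

The basic example is $w = \ind_A$, where $A$ is a single state or a region on
which rejection sampling works.  For another, let $g$ be an unnormalized
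density of $\pi$ and $q$ a proposal density that need not dominate any
multiple of $g$.  Take $w = \min\{1,q/g\}$.  Then $\mu$ is drawn by accepting
proposals with probability $\min\{1,g/q\}$.

Exact simulation of stationary distributions goes back to Asmussen, Glynn and
Thorisson~\cite{asmussengt1992}.  They showed that no algorithm works for all
positive recurrent chains, and they proposed one for regenerative processes
whose cycle length $\tau$ obeys a known tail bound.  It draws $n$ with
probability $\prob(\tau \geq n)/\mean[\tau]$, waits for a cycle of length at
least $n$, and returns the $n$th state of that cycle.  To draw $n$ one must turn
a $p$-coin into a $Cp$-coin for a constant $C>1$, and this was the origin of the
Bernoulli factory problem.  Keane and O'Brien~\cite{keaneo1994} settled
existence, Nacu and Peres~\cite{nacup2005} gave fast factories, and
Huber~\cite{huber2016} gave a linear factory whose expected number of flips is
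optimal up to a constant.

The sampling problem did not benefit in the same way.  Blanchet and
Meng~\cite{blanchetm2005} and Flegal and Herbei~\cite{flegalh2012} developed
the method for chains on general state spaces, the latter from a drift and a
minorization condition.  But the wait for a long cycle takes
$1/\prob(\tau \geq n)$ cycles on average.  The expected running time is
therefore infinite whenever $\tau$ is unbounded, however good the factory is
(see \cite[Section 2.3]{leedl2014}).  Lee, Doucet and
{\L}atuszy\'nski~\cite{leedl2014} used Huber's factory to obtain a finite
expectation when every state jumps to a fixed atom with probability bounded
below.  They do not need reversibility, but their condition forces uniform
ergodicity, which usually fails on unbounded spaces.

Other general methods have other requirements.  Coupling from the
past~\cite{proppw1996} in its original form also needs uniform
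ergodicity~\cite{fosst1998}.  Kendall~\cite{kendall2004} proved that a dominated
version exists in principle for every geometrically ergodic chain, using
couplings that a simulator of the chain does not supply.  The algorithms of
Lov\'asz and Winkler~\cite{lovaszw1995} and of Propp and
Wilson~\cite{proppw1998} for unknown finite chains visit every state.  G\"obel,
Liu, Manurangsi and Pappik~\cite{gobellmp2024} turn a spectral gap into a
perfect sampler with expected time $O(\gamma^{-1}\ln(|\Omega|/\min_x \pi(x)))$.
Their space is finite, and with small probability their algorithm computes the
law of the chain by brute force.

This paper shows that for a reversible chain the gap alone is enough, on any
state space.

\begin{theorem}
\label{THM:upper}
Given $\gamma,\alpha \in (0,1]$, the algorithm of Section~\ref{SEC:algorithm}
yields a sampler that is perfect for all reversible chains with gap $\gamma$ and
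a start of mass $\alpha$, and that has
\[
\mean[T] \leq \frac{60}{\gamma\alpha}.
\]
\end{theorem}

The dependence on both parameters is the best possible.

\begin{theorem}
\label{THM:lower}
Let $\gamma < 1$ and $\alpha < 1/2$.  If a sampler is perfect for all finite
reversible chains with gap $\gamma$ and a start of mass $\alpha$, then over this
class
\[
\sup \mean[T] \geq \frac{1}{4\gamma\alpha}.
\]
\end{theorem}

Total variation error $\delta$ costs only
$O(\gamma^{-1}\ln(1/(\alpha\delta)))$ calls.  So in this model exact sampling is
exponentially more expensive than approximate sampling, as a function of
$\ln(1/\alpha)$.

The regenerative setting of~\cite{flegalh2012} is the following.  There are a
function $V:\Omega \to [1,\infty)$, a set $C$, a distribution $\mu$, and
constants $\rho \in (0,1)$, $b > 0$, $\epsilon > 0$ such that for all $x$,
\begin{equation}
\label{EQN:drift}
PV(x) \leq \rho V(x) + b\ind_C(x), \qquad
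r(x,y)P(x,dy) = \epsilon \ind_C(x)\mu(dy).
\end{equation}
The second condition is the minorization, written in terms of the probability
$r(x,y) \in [0,1]$ that a transition from $x$ to $y$ is a
regeneration~\cite{myklandty1995}.

\begin{theorem}
\label{THM:regen}
Let $P$ be reversible and satisfy~\eqref{EQN:drift} with known $\rho$, $b$ and
$\epsilon$.  Suppose that one can draw from $\mu$, take steps of $P$, and flip
$r(x,y)$-coins.  Then an exact draw from $\pi$ can be made using on average at
most
\[
\frac{30(1 + 4b/\epsilon)}{1-\rho}
\]
steps and draws from $\mu$, with at most one flip per step.
\end{theorem}

Section~\ref{SEC:necessary} shows that neither reversibility nor geometric
ergodicity can be dropped here.

In high dimension the available starts often have exponentially small mass.
Theorem~\ref{THM:lower} says that more structure is then needed, and the usual
structure is an annealing schedule.

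\begin{definition}
\label{DEF:ladder}
A \emph{ladder} of height $K \geq 1$, ratio $\alpha$ and gap $\gamma$ consists
of distributions $\pi_0,\ldots,\pi_K = \pi$ and, for $1 \leq k \leq K$, a
function $w_k:\Omega \to [0,1]$ and a Markov kernel $P_k$.  They must satisfy
\[
p_k := \pi_k(w_k) \geq \alpha, \qquad \pi_{k-1}(dx) = w_k(x)\pi_k(dx)/p_k,
\]
and $P_k$ must be reversible with gap $\gamma$ with respect to $\pi_k$.  The
calls of a sampler are draws from $\pi_0$, steps of any $P_k$, and flips of any
$w_k(x)$-coin.
\end{definition}

\begin{theorem}
\label{THM:ladder}
There is a perfect sampler for ladders of height $K$, ratio $1/2$ and gap
$\gamma$ with $\mean[T] = O(K^2/\gamma)$.  For $\gamma < 1$, every perfect
sampler for this class has $\sup \mean[T] \geq K^2/(8\gamma)$.
\end{theorem}

All constants implied by $O(\cdot)$ are absolute.  The closest earlier bound is
in~\cite{leedl2014}, where Feynman--Kac models are sampled in time quadratic in
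the horizon under assumptions that give uniform ergodicity.

One application is to convex bodies.  Dyer, Frieze and Kannan~\cite{dyerfk1991}
gave a polynomial time approximate sampler, and recent work makes the output
density pointwise at most $1+\delta$ times the uniform one~\cite{kookv2025}.  We
know of no earlier polynomial time sampler with zero error.  As usual for
continuous distributions, exact real arithmetic and uniform random reals are
assumed.

\begin{corollary}
\label{COR:convex}
Let $W \subset \mathbb{R}^d$ be a convex body, given by a membership oracle,
that contains the unit ball and lies in the concentric ball of radius
$R \geq 2$.  An exactly uniform point of $W$ can be drawn with
$O(d^4R^2\ln^3(dR))$ queries on average.  It can also be drawn in expected time
polynomial in $d$ and $\ln R$.
\end{corollary}

Section~\ref{SEC:algorithm} describes the algorithm and shows that it is exact.
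Section~\ref{SEC:upper} bounds its running time and proves
Theorems~\ref{THM:upper} and~\ref{THM:regen}.  Ladders and convex bodies are
treated in Section~\ref{SEC:ladder}, and all the lower bounds in
Section~\ref{SEC:lower}.

\section{Algorithm}
\label{SEC:algorithm}

The algorithm is stated for a chain that can die.  Let $Q$ be a kernel that is
reversible with respect to $\pi$ and has $Q(x,\Omega) \leq 1$.  Put
\[
\kappa(x) = 1 - Q(x,\Omega), \qquad \nu(dx) = \kappa(x)\pi(dx)/\pi(\kappa).
\]
A \emph{move} from $x$ dies with probability $\kappa(x)$, and lands in $dy$ with
probability $Q(x,dy)$.  The algorithm needs moves and draws from $\nu$.  Each of
the upper bounds above comes from a choice of $Q$.

\subsection{Intuition}

Draw a state from $\nu$ and make moves until one dies.  The result is a
regenerative cycle.  A uniformly chosen state of the cycle would have law $\pi$
if cycles were first weighted by their length.  Rejection cannot apply this
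weight, because it is unbounded.  A path has only two ends, however long it is.

A binary tree does not have this defect.  So let each state \emph{fork} with a
small probability $\beta$, in which case it makes two independent moves.  For
small enough $\beta$ this gives a finite tree.  Count each death as a leaf, and
count the initial draw from $\nu$ as one more leaf.  A tree with $n$ forks then
has $n+2$ leaves.

Since $\nu$ is proportional to $\kappa\pi$ and $Q$ is reversible, a birth is a
death read backwards, and the weight of a tree does not depend on the point from
which it is grown.  Growing from a leaf, which we can do, produces each unrooted
tree in proportion to its weight times $n+2$.  Growing three branches from a
fork placed at $X \sim \pi$ would produce it in proportion to its weight times
$n$.  The ratio $n/(n+2)$ is less than 1.  So accept the tree with this
probability, and return a uniformly chosen fork.

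Re-rooting is a familiar idea.  Besag and Clifford~\cite{besagc1989} used it to
build exact significance tests from a Markov chain.  The count above is an
instance of the mass transport principle~\cite{aldousl2007}, which also
underlies the passage between stationary and Palm distributions
in~\cite{holroydp2005}.  Huber's factory~\cite{huber2016} can be read as a
branching process too, since each pending coin is either settled or replaced by
several.  When $\Omega$ is a single point and $\kappa = p \geq 2\beta$, one
trial of the algorithm below is a Bernoulli factory for $\beta/(3p)$.

\subsection{Pseudocode}

The list $A$ holds the states that have yet to move, and the list $F$ holds the
states at the forks.  Both may contain repeats.  One pass through lines 2--7 is
called a \emph{trial}.

\begin{center}
\begin{tabular}{rl}
\toprule
\multicolumn{2}{l}{\textsc{Fork\_Sampler}\ \ \emph{Input:} $Q$, $\nu$, $\bern(\beta)$} \\
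\midrule
1) & Repeat \\
2) & \hspace*{1em} Draw $X \leftarrow \nu$, set $A \leftarrow (X)$ and $F \leftarrow (\,)$ \\
3) & \hspace*{1em} While $A$ is not empty \\
4) & \hspace*{2em} Remove a state $x$ from $A$, draw $B \leftarrow \bern(\beta)$ \\
5) & \hspace*{2em} If $B = 1$, append $x$ to $F$ \\
6) & \hspace*{2em} Make $1+B$ independent moves from $x$, append the survivors to $A$ \\
7) & \hspace*{1em} Draw $i \leftarrow \unif(\{1,\ldots,|F|+2\})$ \\
8) & Until $i \leq |F|$ \\
9) & Return the $i$th entry of $F$ \\
\bottomrule
\end{tabular}
\end{center}

Only a $\beta$-coin is used, and the value of $\beta$ need not be known.  This
will matter in Section~\ref{SEC:ladder}.

\subsection{Details}

By reversibility, $Q$ is a self-adjoint contraction of $L^2(\pi)$, and
\begin{equation}
\label{EQN:form}
D(f) := \langle f,(I-Q)f\rangle
 = \frac12\iint (f(x)-f(y))^2\,\pi(dx)Q(x,dy) + \pi(\kappa f^2).
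\end{equation}
Lemmas~\ref{LEM:finite}--\ref{LEM:cost} assume that for some $\lambda$,
\begin{equation}
\label{EQN:standing}
D(f) \geq \lambda\|f\|^2 \text{ for all } f \in L^2(\pi),
\qquad 0 < \beta \leq \lambda/2.
\end{equation}
Taking $f = 1$ shows that $\lambda \leq \pi(\kappa) \leq 1$, so $\nu$ is well
defined.  Regard the entries placed in $A$ during a trial as the vertices of a
tree whose root is in generation 0.

\begin{lemma}
\label{LEM:finite}
The operator $Q$ has norm at most $1-\lambda$.  For $\pi$-almost every $x$, the
tree grown from a root at $x$ is finite with probability 1.
\end{lemma}

\begin{proof}
Since $Q$ preserves nonnegativity,
$|\langle f,Qf\rangle| \leq \langle |f|,Q|f|\rangle \leq (1-\lambda)\|f\|^2$.
For a self-adjoint operator this bounds the norm.  If the root has law $\pi$,
the expected size of generation $n$ is
\[
(1+\beta)^n\langle 1,Q^n1\rangle \leq [(1+\lambda/2)(1-\lambda)]^n,
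\]
which is summable.
\end{proof}

Because $\nu$ has a density with respect to $\pi$, every trial ends with
probability 1.  The next lemma makes the re-rooting argument precise.

\begin{lemma}
\label{LEM:exact}
In one trial, for every measurable $f \geq 0$,
\[
\mean\left[\frac{1}{|F|+2}\sum_{x \in F} f(x)\right]
 = \frac{\beta}{3\pi(\kappa)}\,\pi(f).
\]
Hence a trial succeeds with probability $\beta/(3\pi(\kappa))$, and the output
of \textsc{Fork\_Sampler} has distribution $\pi$.
\end{lemma}

\begin{proof}
Make a single move from $x$ and grow all of its descendants.  Let $L$ be the
total number of deaths, so that $L = 1$ if the first move dies.  In all
expectations below, infinite trees contribute 0.  For $z \in [0,1]$ let
$u_z(x) = \mean[z^L]$.  A finite tree contains a death, so $u_0 = 0$.
Lemma~\ref{LEM:finite} and $\pi Q \leq \pi$ give $u_1 = 1$ almost everywhere.

Fix $z \in (0,1)$, and let $\theta$ be the operator of multiplication by
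$1-\beta+2\beta u_z$.  The derivative of $u_z(x)$ in $z$ is
$u_z'(x) = \mean[Lz^{L-1}]$.  The quantity $Lz^{L-1}$ is the sum, over the ways
to mark one death, of $z$ raised to the number of unmarked deaths.  Let $g_n(x)$
be the part of this expectation in which exactly $n$ surviving moves lead to the
marked death.  Then $g_0 = \kappa$.  For $n \geq 1$, suppose that the first move
lands at $y$.  With probability $1-\beta$ one move is made from $y$, and it
contributes $g_{n-1}(y)$.  With probability $\beta$ two independent moves are
made.  The mark can follow either of them, and the other contributes $u_z(y)$.
Thus $g_n = Q\theta g_{n-1}$, and
\begin{equation}
\label{EQN:derivative}
u_z' = \sum_{n \geq 0} (Q\theta)^n\kappa.
\end{equation}

Next mark a fork.  A finite tree with $|F|$ forks has $|F|+1$ deaths.  For a
tree with root at $x$, let $h_n(x)$ be the expectation of $z^{|F|+1}$ times the
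sum of $f$ over the forks in generation $n$.  Then $h_0 = \beta f u_z^2$, and
conditioning on whether the root forks gives $h_n = \theta Q h_{n-1}$.

All terms are nonnegative, so sums and integrals may be exchanged.  By
reversibility and~\eqref{EQN:derivative},
\begin{align*}
\mean\Big[z^{|F|+1}\sum_{x \in F} f(x)\Big]
 &= \frac{1}{\pi(\kappa)}\sum_{n \geq 0}\langle \kappa,(\theta Q)^n h_0\rangle \\
 &= \frac{1}{\pi(\kappa)}\sum_{n \geq 0}\langle (Q\theta)^n\kappa,h_0\rangle
  = \frac{\beta}{\pi(\kappa)}\,\pi(f u_z^2 u_z').
\end{align*}
Integrate over $z \in (0,1)$.  On the left,
$\int_0^1 z^{|F|+1}dz = 1/(|F|+2)$.  On the right,
$\int_0^1 u_z^2u_z'\,dz = (u_1^3-u_0^3)/3 = 1/3$ almost everywhere.  This proves
the identity.  Its left side is the expectation of $f$ at the returned state on
the event that the trial succeeds.  The trials are independent and identically
distributed, so the other claims follow.
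\end{proof}

\section{Upper bound on running time}
\label{SEC:upper}

When $\pi(\kappa)$ is small, trials are long but succeed more often.  The two
effects cancel.  For later use, the cost of a move is allowed to depend on the
state.

\begin{lemma}
\label{LEM:cost}
Charge $c(x) \geq 0$ for each move from $x$, where $c \in L^2(\pi)$.  The
expected total charge of \textsc{Fork\_Sampler} is at most $6\|c\|/\beta$.  In
particular, it makes at most $6/\beta$ moves on average.  The expected number of
draws from $\nu$ is $3\pi(\kappa)/\beta$.
\end{lemma}

\begin{proof}
The expected charge in one trial is
$\sum_{n \geq 0}(1+\beta)^{n+1}\nu(Q^nc)$.  Replacing $\beta$ by $\lambda/2$ can
only increase it.  Since $\kappa = (I-Q)1$, it is therefore at most
\[
\frac{\langle 1,\varphi(Q)c\rangle}{\pi(\kappa)},
\qquad\text{where}\quad
\varphi(s) = \frac{(1+\lambda/2)(1-s)}{1-(1+\lambda/2)s}.
\]
By Lemma~\ref{LEM:finite}, the spectrum of $Q$ lies in
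$[-(1-\lambda),1-\lambda]$.  On this interval $\varphi$ is positive and
increasing, and $\varphi(1-\lambda) = (2+\lambda)/(1+\lambda) \leq 2$.  So a
trial costs at most $2\|c\|/\pi(\kappa)$ on average.  By Lemma~\ref{LEM:exact}
the expected number of trials is $3\pi(\kappa)/\beta$, and Wald's identity
finishes the proof.
\end{proof}

Given $P$ and a start $w$, define a move from $x$ as follows.  With probability
$1/2$ take a step of $P$.  Otherwise flip a $w(x)$-coin, die on heads, and stay
at $x$ on tails.  This kernel $Q$ is reversible, and
\begin{equation}
\label{EQN:soft}
\kappa = w/2, \qquad \nu = \mu, \qquad 2D(f) = \cE(f) + \pi(wf^2).
\end{equation}
Suppose that $D(f) \geq \lambda\|f\|^2$ for all $f$, and take
$\beta = \lambda/2$.  Since $\pi(\kappa) \leq 1/2$, Lemma~\ref{LEM:cost} bounds
the expected number of moves and draws together by
\begin{equation}
\label{EQN:fifteen}
12/\lambda + 3/\lambda = 15/\lambda.
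\end{equation}
It remains to find $\lambda$.

\begin{proof}[Proof of Theorem~\ref{THM:upper}]
For $w \in [0,1]$ we have $1/(1+w) \leq 1-w/2$.  By the Cauchy--Schwarz
inequality,
\[
\pi(f)^2 \leq \pi\big((1+w)^{-1}\big)\,\pi\big((1+w)f^2\big)
 \leq (1-\alpha/2)\,\pi\big((1+w)f^2\big).
\]
Using $\gamma \leq 1$,
\[
2D(f) \geq \gamma\big[\var_\pi(f) + \pi(wf^2)\big]
 = \gamma\big[\pi((1+w)f^2) - \pi(f)^2\big] \geq \frac{\gamma\alpha}{2}\|f\|^2.
\]
So $\lambda = \gamma\alpha/4$ works.  Each move is one call,
and~\eqref{EQN:fifteen} gives the result.
\end{proof}

The next proof begins with a known way of turning a drift condition into a
Poincar\'e inequality; see~\cite{bakrycg2008,taghvaeim2022}.

\begin{proof}[Proof of Theorem~\ref{THM:regen}]
Integrate $2f(x)f(y) \leq f(x)^2V(y)/V(x) + f(y)^2V(x)/V(y)$ against the
symmetric measure $\pi(dx)P(x,dy)$.  This gives
$\langle f,Pf\rangle \leq \pi(f^2\,PV/V)$.  Since $V \geq 1$,
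\begin{equation}
\label{EQN:lyapunov}
(1-\rho)\|f\|^2 \leq \cE(f) + b\,\pi(\ind_C f^2).
\end{equation}
Taking $f=1$ shows that $\pi(C) > 0$.

Let $w(x) = \int P(x,dy)\,r(y,x)$.  To flip a $w(x)$-coin, step from $x$ to $y$
and flip an $r(y,x)$-coin.  By reversibility and~\eqref{EQN:drift},
$w(x)\pi(dx) = \epsilon\pi(C)\mu(dx)$, so $w$ and $\mu$ form a start.  From
$f(x)^2 \leq 2(f(x)-f(y))^2 + 2f(y)^2$,
\[
\epsilon\,\pi(\ind_Cf^2) = \iint f(x)^2 r(x,y)\,\pi(dx)P(x,dy)
 \leq 4\cE(f) + 2\pi(wf^2) \leq 8D(f).
\]
Together with~\eqref{EQN:soft} and~\eqref{EQN:lyapunov}, this shows that
$\lambda = (1-\rho)/(2+8b/\epsilon)$ works.  Each move uses one step and at most
one flip, so~\eqref{EQN:fifteen} gives the result.
\end{proof}

\section{Annealing}
\label{SEC:ladder}

This section proves the upper bound in Theorem~\ref{THM:ladder}, in a slightly
stronger form.  Let a step of $P_k$ from $x$ have expected cost $c_k(x)$, where
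$\pi_k(c_k^2) \leq \bar c^{\,2}$ and $\bar c \geq 1$, and let the other calls
cost at most 1.  We show that the expected total cost is
\begin{equation}
\label{EQN:laddercost}
O(\bar c K^2/\gamma).
\end{equation}

Applying Theorem~\ref{THM:upper} recursively would give a bound exponential in
$K$, because each level uses several draws from the level below.  Instead we
apply \textsc{Fork\_Sampler} once, to a simulated tempering
chain~\cite{marinarip1992} that dies at the bottom level.  Regeneration at this
level is due to Geyer and Thompson~\cite{geyert1995}, and M{\o}ller and
Nicholls~\cite{mollern1999} combined tempering with coupling from the past.

Tempering needs estimates of the $p_k$, and this creates a difficulty.  The
estimates are occasionally bad, and then $\lambda$ is very small.  Exactness
requires $\beta \leq \lambda/2$ on every run.  The remedy is to let the fork coin
test the estimates against fresh ones, so that bad estimates make forks rare.

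\subsection{Estimating the ratios}

Let $t = \lceil 3/\gamma\rceil$ and $M_k = ((I+P_k)/2)^t$ for $k \geq 1$.  On
functions of mean zero in $L^2(\pi_k)$, the norm of $M_k$ is at most
$e^{-3/2} < 1/4$.  Let $M_0(x,\cdot) = \pi_0$.  Markov kernels contract $L^2$ of
their stationary law, so the expected cost of applying $M_k$, as a function of
the starting state, has norm at most $t\bar c$ in $L^2(\pi_k)$.

There is an absolute integer constant $c_0$ such that for $y \in [0,1]$,
$p \in [1/2,1]$ and $|s| \leq 4$,
\begin{equation}
\label{EQN:taylor}
(\max\{y,1/4\}/p)^s \leq 1 + s(y-p)/p + c_0(y-p)^2.
\end{equation}
For $y \geq 1/4$ this is Taylor's theorem.  For $y < 1/4$ it holds because
$(y-p)^2 \geq 1/16$ and the other terms are bounded.  Put $N = (c_0+64)K$.

A \emph{pilot run} does the following independently for each
$k \in \{1,\ldots,K\}$.  Draw from $\pi_0$ and apply $M_1,\ldots,M_k$ in turn.
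Apply $M_k$ another $N$ times as a burn-in.  Then, $N$ times, apply $M_k$ and
flip a $w_k$-coin at the current state.  If $y$ is the fraction of heads, set
$\hat p_k = \max\{y,1/4\}$.

It is convenient to repeat the top level.  For $K < k \leq 2K$ let
$\pi_k = \pi$, $M_k = M_K$, $w_k = 1$ and $p_k = \hat p_k = 1$.  The accumulated
errors are
\[
m_0 = 1, \qquad m_k = \prod_{j=1}^k \hat p_j/p_j \quad (1 \leq k \leq 2K).
\]

\begin{lemma}
\label{LEM:pilot}
A pilot run has expected cost $O(K^2t\bar c)$, and $\mean[m_k^s] \leq 3$ for all
$k$ and all $|s| \leq 4$.
\end{lemma}

\begin{proof}
Let $h_j$ be the density with respect to $\pi_j$ of the state after
$M_1,\ldots,M_j$.  We claim that $\pi_j(h_j^2) \leq 2$.  This is true for
$j = 0$.  If it is true for $j-1$, then just before $M_j$ the density is
$h_{j-1}w_j/p_j$.  Its second moment under $\pi_j$ is at most
$\pi_{j-1}(h_{j-1}^2)/p_j \leq 4$, so its variance is at most 3.  After $M_j$
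the variance is at most $3/16$, which proves the claim.  Hence every application
of an $M_j$ in the pilot run begins from a density of norm at most 2, and costs
at most $2t\bar c$ on average.  There are $O(K^2)$ applications and flips.

After the burn-in at level $k$, the density is within $4^{-N}$ of 1 in
$L^1(\pi_k)$.  As $0 < (\hat p_k/p_k)^s \leq 4^4$, replacing the law at that time
by $\pi_k$ changes $\mean[(\hat p_k/p_k)^s]$ by at most $4^{4-N} \leq 64/N$.  In
stationarity $\mean[y] = p_k$, and flips that are $j$ apart have covariance at
most $4^{-j}/4$.  So $\var(y) \leq 1/N$, and~\eqref{EQN:taylor} gives
\[
\mean[(\hat p_k/p_k)^s] \leq 1 + (c_0+64)/N = 1 + 1/K.
\]
By independence, $\mean[m_k^s] \leq (1+1/K)^K < 3$.
\end{proof}

\subsection{The tempering chain}

Fix the result of a pilot run.  Define a move of $Q$ from
$(k,x) \in \{0,\ldots,2K\} \times \Omega$ by choosing one of three options
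uniformly.
\begin{enumerate}
\item Update $x$ by $M_k$.
\item If $k < 2K$, go to $(k+1,x)$ with probability $\hat p_{k+1}$.
\item If $k \geq 1$, go to $(k-1,x)$ with probability $w_k(x)$.  If $k = 0$, die.
\end{enumerate}
In the remaining cases the state does not change.  Since
$m_{k-1}\hat p_k\,\pi_{k-1}(dx) = m_kw_k(x)\,\pi_k(dx)$, the kernel $Q$ is
reversible with respect to the distribution
$\bar\pi(k,dx) \propto m_k\pi_k(dx)$.  Its distribution $\nu$ is $\pi_0$ placed
at level 0.

For a positive vector $y = (y_0,\ldots,y_{2K})$, let
\[
\Psi_s(y) = \frac{1}{2K+1}\sum_{k=0}^{2K}\frac{y_k^s + y_k^{-s}}{2} \geq 1.
\]
The next lemma is a decomposition bound in the spirit of~\cite{madrasr2002}.  It
holds whether or not the estimates are good.

\begin{lemma}
\label{LEM:tempering}
In $L^2(\bar\pi)$, the kernel $Q$ satisfies $D(f) \geq \lambda\|f\|^2$ with
$\lambda = 1/(216K^2\Psi_1(m)^2)$.
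\end{lemma}

\begin{proof}
Both sides scale in the same way, so use the unnormalized measure
$m_k\pi_k(dx)$.  Write $f_k = f(k,\cdot)$ and
\[
a_k = \pi_k(f_k), \qquad v_k = \var_{\pi_k}(f_k), \qquad
e_k = \pi_{k-1}\big((f_k-f_{k-1})^2\big).
\]
Let $\Sigma = a_0^2 + \sum_{k \geq 0}m_kv_k + \sum_{k \geq 1}m_ke_k$.
By~\eqref{EQN:form},
\[
3D(f) \geq \frac34\sum_{k \geq 0}m_kv_k + \sum_{k \geq 1}m_kp_ke_k + \pi_0(f_0^2)
 \geq \Sigma/2.
\]
Because $\pi_{k-1} \leq 2\pi_k$,
\[
|a_k - a_{k-1}| \leq |\pi_{k-1}(a_k - f_k)| + |\pi_{k-1}(f_k-f_{k-1})|
 \leq \sqrt{2v_k} + \sqrt{e_k}.
\]
Summing and applying Cauchy--Schwarz gives
$a_k^2 \leq 3\big(\sum_{j \geq 0} m_j^{-1}\big)\Sigma$ for every $k$.  Hence
\[
\|f\|^2 = \sum_k m_k(v_k+a_k^2)
 \leq 4\Big(\sum_k m_k\Big)\Big(\sum_k m_k^{-1}\Big)\Sigma
 \leq 4(2K+1)^2\Psi_1(m)^2\,\Sigma.
\]
Now use $2K+1 \leq 3K$ and $\Sigma \leq 6D(f)$.
\end{proof}

\subsection{The fork coin}

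The vector $m$ is unknown, and so is $\lambda$.  But if a second pilot run gives
estimates $\hat p'$ with errors $m'$, then the ratios
$m_k/m_k' = \prod_{j \leq k}\hat p_j/\hat p_j'$ are known.  Flip the fork coin as
follows.  First flip a $\beta_0$-coin, where $\beta_0 = 1/(1296K^2)$.  On tails,
return tails.  On heads, make a fresh pilot run and return heads with
probability $1/\Psi_2(m/m')$.  Given $m$, these flips are independent, with
probability of heads
\[
\beta = \beta_0\,\mean\big[1/\Psi_2(m/m') \bigm| m\big].
\]

\begin{lemma}
\label{LEM:coin}
For every value of $m$, and with $\lambda$ as in Lemma~\ref{LEM:tempering},
\[
\frac{\beta_0}{3\Psi_2(m)} \leq \beta \leq \frac{\lambda}{2}.
\]
\end{lemma}

\begin{proof}
Write $m_k^{\pm1} = (m_k/m_k')^{\pm1}(m_k')^{\pm1}$.  Cauchy--Schwarz gives
$\Psi_1(m)^2 \leq \Psi_2(m/m')\Psi_2(m')$.  By Lemma~\ref{LEM:pilot},
$\mean[\Psi_2(m')] \leq 3$, so $\beta \leq 3\beta_0/\Psi_1(m)^2 = \lambda/2$.
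The same lemma gives $\mean[\Psi_2(m/m') \mid m] \leq 3\Psi_2(m)$, and the lower
bound follows from Jensen's inequality.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{THM:ladder}]
Make one pilot run.  Then run \textsc{Fork\_Sampler} repeatedly, with the
tempering chain and the fork coin above, until its output $(k,x)$ has
$k \geq K$.  Return $x$.  By Lemmas~\ref{LEM:tempering} and~\ref{LEM:coin},
condition~\eqref{EQN:standing} holds for every value of $m$.  So given $m$, each
run has output law $\bar\pi$, and $x$ has law exactly $\pi$.

The expected cost of a move has norm $O(t\bar c)$ in $L^2(\bar\pi)$.  Given the
past, a flip of the fork coin has expected cost
$\beta_0 \cdot O(K^2t\bar c) = O(t\bar c)$.  Neither these flips nor the draws
from $\nu$ outnumber the moves.  By Lemmas~\ref{LEM:cost} and~\ref{LEM:coin},
the expected cost of one run given $m$ is
$O(t\bar c/\beta) = O(K^2t\bar c\,\Psi_2(m))$.  The expected number of runs given
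$m$ is
\[
\frac{\sum_k m_k}{(K+1)m_K} \leq \frac{4\Psi_1(m)}{m_K}.
\]
H\"older's inequality with exponents $2,4,4$ and Lemma~\ref{LEM:pilot} give
$\mean[m_i^{\pm2}m_j^{\pm1}m_K^{-1}] \leq 3$ for all $i$, $j$ and all choices of
sign.  Hence $\mean[\Psi_2(m)\Psi_1(m)/m_K] \leq 3$.  Adding the cost of the
first pilot run proves~\eqref{EQN:laddercost}.
\end{proof}

\subsection{Convex bodies}

A step of hit-and-run chooses a uniformly random line through the current point,
and then a uniform point on the chord that the body cuts from this line.  It is
reversible for the uniform distribution.  Three published facts are used.
\begin{enumerate}
\item In a convex body in $\mathbb{R}^d$ of diameter $\Delta$ that contains a
unit ball, hit-and-run has conductance at least an absolute constant times
$1/(d\Delta)$ \cite{lovaszv2006}.
\item A reversible chain with conductance $\Phi$ has gap an absolute constant
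times $\Phi^2$ \cite{lawlers1988}.
\item For $W$ as in Corollary~\ref{COR:convex}, a deterministic algorithm finds,
in time polynomial in $d$ and $\ln R$, an affine map after which the same
hypotheses hold with $R = O(d^{3/2})$ (\cite[Chapter 4]{grotschells1988}; this is
the rounding step of~\cite{dyerfk1991}).
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{COR:convex}]
Let $W_k$ be the intersection of $W$ with the ball of radius $2^{k/d}$, for
$0 \leq k \leq K = \lceil d\log_2R\rceil$.  Let $\pi_k$ be uniform on $W_k$, let
$w_k$ be the indicator of $W_{k-1}$, and let $P_k$ be hit-and-run in $W_k$.
Convexity gives $W_k \subseteq 2^{1/d}W_{k-1}$, so $p_k \geq 1/2$.  By the first
two facts this is a ladder with $1/\gamma = O(d^2R^2)$.

A step can be taken exactly with membership queries.  In each of the two
directions along the line, test the points at distances $4R,2R,R,R/2,\ldots$ from
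$x$ until one lies in $W_k$.  The last points found outside bound a segment that
contains the chord and is at most twice as long.  Sample the chord by rejection
from this segment.  If $\delta(x)$ is the distance from $x$ to the boundary of
$W_k$, the expected number of queries is $O(1+\ln(R/\delta(x)))$.  For
$s \in (0,1)$, every point of $(1-s)W_k$ has $\delta \geq s$, so
$\pi_k(\delta < s) \leq 1-(1-s)^d \leq ds$.  Therefore $\bar c = O(\ln(dR))$,
and~\eqref{EQN:laddercost} gives the first claim.  For the second claim, apply
the third fact beforehand.  The work between queries is polynomial.
\end{proof}

\section{Lower bound on running time}
\label{SEC:lower}

A chain with a start is a ladder of height 1.  So Theorem~\ref{THM:lower} and the
lower bound in Theorem~\ref{THM:ladder} can be proved together.  The idea is
that a chain with a large gap can hide a region of tiny mass in which the ratios
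$p_k$ appear larger than they are.  A sampler that cannot tell the two ratios
apart will return states of this region too often.

\subsection{A hidden region}

For $p \in (0,1)$ define a distribution $H_k^p$ on $\{0,\ldots,k\}$ as follows.
Begin at $k$ and flip $p$-coins, going down by one for each head, and stop at the
first tail or on reaching 0.  Then
\begin{equation}
\label{EQN:rank}
H_k^p(\ell) = p\,H_{k-1}^p(\ell) \quad\text{for } \ell < k.
\end{equation}
Given integers $J$ and $n$, let
$\Omega = \{0,\ldots,K\} \times \{1,\ldots,(J+1)n\}$.  Call the two coordinates
the \emph{rank} and the \emph{label}, and let $w_k$ indicate that the rank is
less than $k$.  In the \emph{plain ladder} with parameter $p$, the distribution
$\pi_k$ is the product of $H_k^p$ and the uniform distribution on labels, and
$P_k(x,\cdot) = \pi_k$.  This ladder has ratio $p$ and gap 1.

The states returned to a sampler form a forest.  Draws from $\pi_0$ are the
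roots, and a step from $x$ gives a child of $x$.  (If a state is returned more
than once, later references are to its first occurrence.)  For $p' \in (p,1)$ let
\[
\Lambda = \prod H_k^{p'}(\ell)/H_k^p(\ell).
\]
The product is over the steps in the tree that contains the output, where $k$ is
the level of the step and $\ell$ is the rank it returned.

\begin{lemma}
\label{LEM:hidden}
Let $\gamma < 1$ and $0 < p < p' < 1$.  Suppose that a sampler is perfect for all
finite ladders of height $K$, ratio $p$ and gap $\gamma$, and has
$\sup\mean[T] < \infty$.  Then for every $\eta > 0$ there are a plain ladder with
parameter $p$ and an event $G$ such that, on this ladder,
\[
\prob(G) \geq 1-\eta \qquad\text{and}\qquad
\mean[\Lambda\ind_G] \leq (1+\eta)(p/p')^K.
\]
\end{lemma}

\begin{proof}
Let $G$ be the event that $T \leq J$ and all returned labels are distinct.  On
the plain ladder, $\prob(G) \geq 1 - \sup\mean[T]/J - J^2/n$.  Choose $J$ and
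then $n > J$ so large that this is at least $1-\eta$ and
$(1-J/n)^{-J} \leq 1+\eta$.  They stay fixed from now on.

We build other ladders on the same space, with the same $w_k$.  Partition the
labels into \emph{types} $0,\ldots,J$, with $n$ labels of each type.  Put
$p(0) = p$, and $p(i) = p'$ for $i \geq 1$.  For small $q > 0$, let $\sigma_k$ be
the distribution on types with
\[
\sigma_k(i) \propto q^i\,p(i)^{-k}.
\]
To draw from the new $\pi_k$, choose a type $i$ from $\sigma_k$, and then
independently a uniform label of type $i$ and a rank from $H_k^{p(i)}$.
By~\eqref{EQN:rank}, $\pi_{k-1}$ is proportional to $w_k\pi_k$, and
$p_k = \sum_i\sigma_k(i)p(i) \geq p$.

Define a chain $B_k$ on types by
\[
B_k(i,i-1) = 1-\sqrt q \quad (i \geq 1), \qquad
B_k(i,i+1) = (1-\sqrt q)\frac{\sigma_k(i+1)}{\sigma_k(i)} \quad (i < J),
\]
with the remaining probability on the diagonal.  For small $q$ this is a Markov
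matrix, and it is reversible for $\sigma_k$.  A step of $P_k$ updates the type by
$B_k$ and then redraws the label and rank from $\pi_k$ given the new type.  So
$P_k$ is reversible for $\pi_k$ and has the same nonzero eigenvalues as $B_k$.  As
$q \to 0$, $B_k$ tends to the matrix of the map $i \mapsto \max\{i-1,0\}$, whose
eigenvalues are $1,0,\ldots,0$.  Hence for small $q$ the new ladder has gap
$\gamma$, and the sampler is exact on it.  In particular, the output has type $J$
with probability
\begin{equation}
\label{EQN:typeJ}
\sigma_K(J) = (1+o(1))\,q^J(p/p')^K,
\end{equation}
where $o(1)$ refers to $q \to 0$.  This holds for every partition, so it holds
when the partition is uniformly random.

A \emph{transcript} lists the calls, their answers, and the output.  Its
probability is the product of the probabilities of the answers and a factor that
depends only on the sampler.  Fix one of the finitely many transcripts in $G$
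that are possible on the plain ladder.  Prescribe types for its labels as
follows.  In the tree that contains the output, a vertex at distance $j$ from the
output gets type $J-j$.  This is at least 1, since the tree has at most $J$
vertices.  All vertices of other trees get type 0.  We compare two probabilities:
that the random partition has these types and the new ladder produces the
transcript, and that the plain ladder produces it.

\emph{Labels.}  If the transcript has $s \leq J$ labels, the partition gives them
the prescribed types with probability at least $((n-J)/((J+1)n))^s$.  Given its
type, each label is then drawn with probability $1/n$.  In the plain ladder each
has probability $1/((J+1)n)$.  The ratio is at least $(1-J/n)^J$.

\emph{Ranks and flips.}  The ranks contribute the ratio $\Lambda$.  The flips are
determined by the ranks.

\emph{Types.}  Let the output be at depth $h$ in its tree.  The root of this tree
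has type $J-h$, which has probability $(1+o(1))q^{J-h}$.  Each of the $h$ steps
from the root to the output raises the type by one, with probability
$(1+o(1))q$.  Every other step in this tree lowers the type by one, with
probability $1-o(1)$.  Every draw or step in another tree gives type 0, with
probability $1-o(1)$.  The product is $(1+o(1))q^J$, whatever the value of $h$.

Under the prescribed types the output has type $J$.  Summing over transcripts
gives
\[
\sigma_K(J) \geq (1+o(1))\,q^J(1-J/n)^J\,\mean[\Lambda\ind_G],
\]
with the expectation taken on the plain ladder.  Compare with~\eqref{EQN:typeJ}
and let $q \to 0$.
\end{proof}

\subsection{The two lower bounds}

\begin{proof}[Proof of Theorem~\ref{THM:lower} and of the lower bound in
Theorem~\ref{THM:ladder}]
Take a perfect sampler for gap $\gamma$, and assume that
$T^* = \sup\mean[T]$ is finite.  Fix $g \in (\gamma,1)$.  If $P_k$ has gap
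$\gamma/g$, then $(1-g)I + gP_k$ has gap $\gamma$.  Running the sampler on these
lazy kernels gives a perfect sampler for gap $\gamma/g < 1$.  It makes at most
$T^*$ calls on average, and the number $S$ of its steps of the original kernels
satisfies $\mean[S] \leq gT^*$.  We apply Lemma~\ref{LEM:hidden} to this sampler.

For Theorem~\ref{THM:lower}, take $K = 1$, $p = \alpha$ and $p' = 2\alpha$.  Each
factor of $\Lambda$ is $2$ or $(1-2\alpha)/(1-\alpha)$, so
$\Lambda \geq (1-2\alpha)^S \geq 1-2\alpha S$.  Therefore
\[
1 - \eta - 2\alpha gT^* \leq \mean[\Lambda\ind_G] \leq (1+\eta)/2.
\]
Letting $\eta \to 0$ and $g \to \gamma$ gives $T^* \geq 1/(4\gamma\alpha)$.

For Theorem~\ref{THM:ladder}, take $p = 1/2$ and $p' = (1+\delta)/2$ with
$\delta = 1/(2K)$, so that $(p/p')^K \leq 2/3$.  On the plain ladder, generate
each rank by fair flips $\xi \in \{-1,1\}$, with $\xi = 1$ for heads.  The total
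number $Y$ of these flips has $\mean[Y] \leq 2\mean[S]$.  Also $\Lambda$ is the
product of $1+\delta\xi$ over the flips in the tree that contains the output.
Let $Z_j$ be the sum of the flips in the $j$th tree.  The tree to which a flip
belongs is decided before the flip is made, so orthogonality of martingale
increments gives $\sum_j\mean[Z_j^2] = \mean[Y]$.  Since
$\ln(1+\delta\xi) \geq \delta\xi-\delta^2$ for $\delta \leq 1/2$,
\[
\Lambda \geq 1 + \ln\Lambda \geq
 1 - \delta\Big(\sum_j Z_j^2\Big)^{1/2} - \delta^2Y.
\]
Put $x = \delta\sqrt{2gT^*}$.  Then
$1-\eta-x-x^2 \leq \mean[\Lambda\ind_G] \leq 2(1+\eta)/3$.  Letting $\eta \to 0$
gives $x+x^2 \geq 1/3$, so $x \geq 1/4$.  Hence $gT^* \geq K^2/8$, and letting
$g \to \gamma$ finishes the proof.
\end{proof}

\subsection{Both hypotheses are needed}
\label{SEC:necessary}

If $P$ is not reversible but its time reversal $P^*$ can be simulated, then
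Theorem~\ref{THM:upper} applies to $(P+P^*)/2$, which has the same form $\cE$.
With forward steps alone the conclusion fails.

\begin{proposition}
\begin{enumerate}
\item[(a)] There is a class of nonreversible chains, satisfying~\eqref{EQN:gap}
and~\eqref{EQN:drift} with common constants and having starts of mass $1/2$, on
one member of which every perfect sampler for the class has $\mean[T] = \infty$.
\item[(b)] There is a reversible chain, started at a state whose return time has
all moments finite, on which every perfect sampler has $\mean[T] = \infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both parts $w = \ind_{\{0\}}$ and $\mu$ is the point mass at 0.

(a) Let $\Omega = \mathbb{Z}$.  From 0, the chain $P$ stays with probability
$1/2$ and jumps to $j \neq 0$ with probability $2^{-|j|-2}$.  From $j \neq 0$ it
moves one unit toward 0.  Then $\pi(0) = 1/2$ and $\pi(j) = 2^{-|j|-2}$ for
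$j \neq 0$.  Obtain $P^{(n)}$ by redirecting the jump from 0 to $-n$ so that it
lands at $n$.  For $1 \leq j \leq n$, this moves stationary mass $2^{-n-3}$ from
$-j$ to $j$.

All these chains satisfy~\eqref{EQN:drift} with $V(j) = (3/2)^{|j|}$,
$\rho = 2/3$, $b = 2$, $C = \{0\}$, $\epsilon = 1/2$ and $r = \ind_{\{(0,0)\}}$.
Their stationary laws lie between $\pi/2$ and $3\pi/2$.  So in any set that
avoids 0, the states nearest to 0 on the two sides carry at least $1/6$ of its
mass, and they leave the set in one step.  The average of each chain and its time
reversal therefore has conductance at least $1/6$, which
gives~\eqref{EQN:gap} with a common $\gamma$~\cite{lawlers1988}.

Runs of a sampler on $P$ and on $P^{(n)}$ can be coupled so that they differ with
probability at most $2^{-n-2}\mean[T]$, where $T$ is the running time on $P$.
Their probabilities of a positive output differ by $n2^{-n-3}$.  So
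$\mean[T] \geq n/2$ for every $n$.

(b) Let $\Omega = \{0,1,2,\ldots\}$.  From 0 jump to $j \geq 0$ with probability
$2^{-j-1}$.  From $j \geq 1$ return to 0 with probability $1/j$, and otherwise
stay.  This chain is reversible, with $\pi(j) = \pi(0)\,j\,2^{-j-1}$ for
$j \geq 1$, and the return time to 0 has all moments.  A sampler sees the state
$j \geq 1$ with probability at most $2^{-j-1}\mean[T]$.  So
$\mean[T] \geq j\pi(0)$ for every $j$.
\end{proof}

\section{Conclusions}

A bound on the spectral gap of a reversible chain gives a perfect sampler on any
state space.  Its expected cost is of order $1/(\gamma\alpha)$ from a start of
mass $\alpha$, and of order $K^2/\gamma$ from a ladder of height $K$.  Neither
order can be improved by an algorithm that only runs the chains.  For reversible
geometrically ergodic chains, letting the regenerative cycles branch removes the
infinite expected running time of the method of Asmussen, Glynn and Thorisson.

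The method needs a valid bound on the gap in advance, which coupling from the
past does not.  Only the mean of the running time has been bounded here, and the
best possible tails are left open.  No attempt was made to optimize the constant
in Theorem~\ref{THM:ladder} or the exponents in Corollary~\ref{COR:convex}.

\end{document}
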